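\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gS}{\mathfrak{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\tr}{\operatorname{tr}}
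\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Almost sure scattering for random $L^{d+1}$ potentials]{ALMOST SURE SCATTERING AND ABSENCE OF EMBEDDED EIGENVALUES FOR SCHR\"ODINGER OPERATORS WITH RANDOM $L^{d+1}$ POTENTIALS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $-\Delta+V_\omega$ on $L^2(\R^d)$, $d\geq2$, where $V_\omega$ is a real potential in $L^{d+1}(\R^d)$ multiplied by independent centred random variables on unit cubes. We show that, almost surely, the positive spectrum is purely absolutely continuous and the wave operators exist and are complete. This doubles the exponent in the theorems of Ionescu--Schlag and Koch--Tataru. It settles two questions of Cuenin, Merz and Stefanescu, and it reaches the endpoint of the range they predicted. The proof turns a Schatten bound for the spectral measure into bounds for the random resolvent, with no logarithmic loss.
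\end{abstract}
\maketitle

\section{Introduction and main results}

Let $H=-\Delta+V$ be a Schr\"odinger operator on $L^2(\R^d)$, $d\geq 2$, with a real potential $V\in L^s(\R^d)$, and let $H_0=-\Delta$. We ask for which $s$ the positive spectrum of $H$ is purely absolutely continuous and the wave operators
\[
\Omega_\pm=\operatorname*{s-lim}_{t\to\pm\infty}\e^{\I tH}\e^{-\I tH_0}
\]
exist and are complete. No pointwise decay of $V$ is assumed.

\subsection{Deterministic potentials}
The classical theory \cite{Ag} covers potentials that decay like $|x|^{-1-\eps}$. Goldberg--Schlag \cite{GS} and Ionescu--Schlag \cite{IS} rebuilt it on the Stein--Tomas theorem and the uniform Sobolev inequalities of \cite{KRS}. For $V\in L^{(d+1)/2}$, it is shown in \cite{IS} that the wave operators exist and are complete and that there is no singular continuous spectrum. Koch--Tataru \cite{KT} proved that such potentials have no positive eigenvalues, improving a result of Ionescu--Jerison \cite{IJ}. For every $s>(d+1)/2$ there are potentials in $L^s$ with a positive eigenvalue \cite{IJ,FSi}.

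\subsection{Random potentials}
Let $Q_j=j+[0,1)^d$ and
\begin{equation}\label{model}
H_\omega=-\Delta+V_\omega,\qquad V_\omega=\sum_{j\in\Z^d}\omega_j\one_{Q_j}V,
\end{equation}
where the $\omega_j$ are independent real random variables. Cancellation should now allow $V$ to decay more slowly.

Motivated by work of Rodnianski--Schlag \cite{RoS}, Bourgain \cite{B02} proved existence and completeness of the wave operators on $\Z^2$ for potentials decaying like $|j|^{-1/2-\eps}$. See \cite{De} for absolutely continuous spectrum in $\R^3$ at this rate of decay. In \cite{B03}, Bourgain treated the weighted space $\langle j\rangle^{-\eps}\ell^3(\Z^2)$, and Cuenin--Schippa \cite{CS} sketched a version for $\Z^3$. In the continuum, Cuenin--Merz \cite{CM} bounded the eigenvalues of \eqref{model} in terms of $\|V\|_{L^s}$ for $s<d+1$, allowing complex $V$. At $s=d+1$ their bounds lose a weight, or a power of the logarithm of the size of the support.

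Cuenin, Merz and Stefanescu \cite[Section 1.3(ii)]{CMS} recently raised the following two problems.
\begin{itemize}
\item Prove that the wave operators for random potentials on $\R^d$ almost surely exist and are complete beyond the Ionescu--Schlag exponent. They expect this for $V\in L^{d+1-\eps}$.
\item Decide whether randomization improves the theorems of Ionescu--Jerison and Koch--Tataru on the absence of embedded eigenvalues.
\end{itemize}

\subsection{Main results}
We solve both problems, and we do not lose an $\eps$. Throughout the paper,
\[
q=d+1,\qquad [V]=\Big(\sum_{j\in\Z^d}\|V\|_{L^d(Q_j)}^{q}\Big)^{1/q}.
\]
Note that $[V]\leq\|V\|_{L^s}$ for $d\leq s\leq d+1$. We write $B_\rho=\{|x|<\rho\}$, and for a compact interval $I\subset(0,\infty)$ we set $I_\pm=\{z:\re z\in I,\ 0<\pm\im z\leq1\}$.

\begin{theorem}\label{thm:main}
Let $d\geq2$ and let $V$ be real with $[V]<\infty$, for instance $V\in L^{d+1}(\R^d)$. Assume that the $\omega_j$ are centred and uniformly bounded, or that they are symmetric with $\sup_j\mathbf E|\omega_j|^{d+1}<\infty$. Then the following holds almost surely.
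\begin{enumerate}[\rm(a)]
\item For every compact interval $I\subset(0,\infty)$,
\[
\sup_{z\in I_\pm}\ \sup_{\rho,\rho'\geq1}\ (\rho\rho')^{-1/2}\|\one_{B_\rho}(H_\omega-z)^{-1}\one_{B_{\rho'}}\|<\infty .
\]
In particular, $H_\omega$ has no positive eigenvalues and no singular continuous spectrum.
\item The wave operators exist, and $\Ran\Omega_\pm=\Ran\one_{(0,\infty)}(H_\omega)$.
\end{enumerate}
\end{theorem}

\begin{remark}
i) Bernoulli and Gaussian variables are both allowed. The distribution need not have a density, and the potential need not be small.

ii) The examples of \cite{IJ,FSi} satisfy $|V(x)|\lesssim(1+|x_1|+|x'|^2)^{-1}$, so they lie in $L^{d+1}$. Hence random signs almost surely remove their positive eigenvalues, and the exceptional null set in the theorem can be nonempty.

iii) Our assumption neither implies nor follows from the pointwise decay assumed in \cite{B02,De}. We make no statement about the threshold $0$ or about exponents above $d+1$.

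iv) It suffices to prove the theorem when
\begin{equation}\label{omega}
\mathbf E\omega_j=0,\qquad|\omega_j|\leq1 .
\end{equation}
Indeed, in the symmetric case we condition on the $|\omega_j|$ and absorb them into $V$, which keeps $[V]$ finite almost surely. We assume \eqref{omega} from now on.
\end{remark}

Our starting point is an idea of Cuenin and Keedle-Isack \cite{CK}, who built on \cite{Tao,CM}. They showed that a Schatten bound for the spectral measure yields a Schatten bound for the resolvent. The logarithm lost in the naive argument is removed by a horizontal dyadic decomposition of the potential and the decay of the resolvent kernel between distant pieces. We use this scheme first for the free resolvent and then, through a martingale with values in a Schatten class, for the random one. One outcome is the following estimate.

\begin{theorem}\label{thm:res}
Let $I\subset(0,\infty)$ be a compact interval and $\eps>0$. There is $C=C(d,I,\eps)$ such that for every real $V$, with probability at least $1-C[V]^q$,
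\begin{equation}\label{eq:res}
\big\|\one_{B_\rho}\big((H_\omega-z)^{-1}-(H_0-z)^{-1}\big)\one_{B_{\rho'}}\big\|\leq\eps\sqrt{\rho\rho'}
\end{equation}
for all $z\in I_\pm$ and all $\rho,\rho'\geq1$.
\end{theorem}

\begin{remark}
i) In \cite{Tao,CM,CK} the logarithm is paid for by lowering the Lebesgue exponent. We pay for it with a gain between pieces of different size, see (A1) below. This is why the endpoint survives. It also makes Tao's sparse covering lemma unnecessary.

ii) Schatten norms are essential, although the conclusion concerns the operator norm. Triangular truncation and the noncommutative Khintchine inequality have dimension-free constants in $\gS^p$ for $2\leq p<\infty$, but not for $p=\infty$. The Khintchine inequality was applied to the Dyson series of random Schr\"odinger operators in \cite{BDH}, whereas \cite{B02,B03,CM} use entropy bounds.

iii) Our argument also applies to the Laplacian conjugated by a linear exponential weight. This gives a random Carleman estimate, by the method of Koch--Tataru \cite{KT} of combining local parametrices with a global $L^2$ estimate.
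\end{remark}

\section{Spectral measure and free resolvent estimates}

We write $D=-\I\nabla$ and $R_0(z)=(H_0-z)^{-1}$. A \emph{cube} is one of the $Q_j$. Implicit constants may depend on $d$ and $I$. Let
\[
\cF_\mu f(\theta)=2^{-1/2}\mu^{(d-2)/4}\widehat f(\sqrt\mu\,\theta),\qquad\theta\in\mathbb S^{d-1},\quad\mu>0 .
\]
The map $f\mapsto(\cF_\mu f)_{\mu>0}$ is unitary and diagonalizes $H_0$, and $\pi\cF_\mu^*\cF_\mu=\im R_0(\mu+\I0)$. Our input is the spectral measure estimate of Frank--Sabin \cite[Theorem 2]{FS},
\begin{equation}\label{FS}
\|W\cF_\mu^*\cF_\mu W\|_{\gS^{q}}\lesssim\|W\|_{L^q}^2 .
\end{equation}
We also use the Agmon--H\"ormander estimates \cite{AH}
\begin{equation}\label{AH}
\sup_{\rho\geq1}\rho^{-1/2}\|\one_{B_\rho}\cF_\mu^*g\|\asymp\|g\|,\qquad
\|\one_{B_\rho}R_0(z)\one_{B_{\rho'}}\|\lesssim\sqrt{\rho\rho'} .
\end{equation}
These bounds are locally uniform in $\mu>0$, and uniform in $z\in I_\pm$ and $\rho,\rho'\geq1$.

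\begin{definition}
A family $\cK$ of linear maps from $L^2_{\rm comp}(\R^d;\C^n)$ to $L^2_{\rm loc}(\R^d;\C^n)$ is \emph{admissible} if there are $C,c>0$ with the following properties.
\begin{enumerate}[label=(A\arabic*)]
\item For $K\in\cK$, bounded measurable sets $A,B$ and $|s|\leq c$,
\[
\|\one_AK\one_B\|_{\gS^{2q}}\leq C|A|^{1/q+s}|B|^{1/q-s}.
\]
\item For $K\in\cK$ and cubes $Q,Q'$, we have $\|\one_QK\one_{Q'}\|\leq C(1+\dist(Q,Q'))^{-c}$.
\item If $A$ is a finite union of cubes and $0<\sigma<1$, then $\cK$ contains a $\sigma$-net of at most $(2|A|/\sigma)^C$ elements for the seminorm $\|\one_AK\one_A\|$.
\end{enumerate}
\end{definition}

Admissibility is preserved by adjoints, finite unions, sums, multiplication by scalars from a bounded set, and the formation of block matrices.

\begin{proposition}\label{prop:free}
Fix $\lambda\geq1$ and $\eta\in\R^d$ with $0<|\eta|\leq1$. The operators $\lambda^{-2}m(D/\lambda)$, where $m$ is one of
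\[
(|\xi|^2-z)^{-1}\ \ (z\in I_\pm),\qquad(|\xi|^2+2\I\eta\cdot\xi-\mu)^{-1}\ \ (\mu\in I),\qquad\langle\xi\rangle^{-2},
\]
form an admissible family, with constants independent of $\lambda$ and $\eta$. Moreover, $\one_QR_0(z)\one_{Q'}$ is H\"older continuous on $I_+$ and on $I_-$, uniformly in the cubes $Q,Q'$.
\end{proposition}

\begin{proof}
Let $\lambda=1$ first. Fix a real radial $\chi\in C_c^\infty(\R^d\setminus\{0\})$ that equals $1$ near $\{|\xi|^2\in I\}$. The functions $(1-\chi)m$ and $\langle\xi\rangle^{-2}$ are symbols of order $-2$ that are Lipschitz in $z$ or $\mu$. Their kernels decay rapidly away from the origin. They satisfy (A1) by the Kato--Seiler--Simon inequality $\|\one_A\langle D\rangle^{-1}\|_{\gS^r}\lesssim|A|^{1/r}$, $r>d$.

It remains to treat $\chi m$ with $m=(|\xi|^2-\mu-\I\gamma(\xi))^{-1}$. Here $\gamma$ is either a constant or, after a rotation, $\beta\xi_1$ with $0<\beta\leq2$. By complex conjugation it suffices to consider the part where $\gamma>0$. Let $(\zeta_k)_{k\geq0}$ be a smooth dyadic partition of unity on $[0,\infty)$. Then $\one_{\gamma>0}\chi m=\sum_km_k$, where
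\[
m_k(\xi)=\I\one_{\gamma>0}\chi(\xi)\int_0^\infty\zeta_k(t)\e^{-\I t(|\xi|^2-\mu)-t\gamma(\xi)}\,\rd t .
\]
We claim that
\begin{equation}\label{mk}
|m_k(\xi)|\lesssim2^k\big(1+2^k\big||\xi|^2-\mu\big|\big)^{-2},\qquad\|\check m_k\|_\infty\lesssim2^{-k(d-1)/2}.
\end{equation}
This is trivial for $k=0$. For $k\geq1$ the first bound follows by integrating by parts in $t$.

For the second bound, put $T=2^k$, $t=Ts$ and $x=Ty$. Then $\check m_k(x)$ is $T$ times an oscillatory integral in $(s,\xi)$, with $s\asymp1$, large parameter $T$ and phase $y\cdot\xi-s(|\xi|^2-\mu)$. We must show that this integral is $O(T^{-(d+1)/2})$. The Hessian of the phase is nondegenerate for $\xi\neq0$, so stationary phase applies when the amplitude is uniformly smooth. This covers constant $\gamma$. For $\gamma=\beta\xi_1$ it covers, after a smooth splitting, the part $\xi_1\geq c_0:=\frac14\sqrt{\min I}$. On the part $\xi_1\leq2c_0$ we write
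\[
\one_{\xi_1>0}\e^{-Ts\beta\xi_1}=\int_0^\infty\one_{0<\xi_1<\sigma/(T\beta)}\,s\e^{-s\sigma}\,\rd\sigma .
\]
This leaves an interval of integration in $\xi_1$ and a smooth amplitude whose derivatives are integrable in $\sigma$. Unless $|y'|\asymp1$, the phase is nonstationary in $(s,\xi')$. If $|y'|\asymp1$, it has a single nondegenerate critical point in these $d$ variables, with critical value $y_1\xi_1+|y'|(\mu-\xi_1^2)^{1/2}$. Stationary phase gives a factor $T^{-d/2}$, and van der Corput's lemma in $\xi_1$ gives a further $T^{-1/2}$. This proves \eqref{mk}.

By \eqref{FS} and the first bound in \eqref{mk},
\[
\|m_k(D)\one_B\|_{\gS^{2q}}^2=\|\one_B|m_k|^2(D)\one_B\|_{\gS^q}\lesssim2^k|B|^{2/q}.
\]
The second bound controls the Hilbert--Schmidt norm. Therefore
\begin{align*}
\sum_k\|\one_Am_k(D)\one_B\|_{\gS^{2q}}
&\lesssim\sum_{k\in\Z}\min\big(2^{k/2}|B|^{1/q},\,2^{-k(d-1)/2}|A|^{1/2}|B|^{1/2}\big)\\
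&\lesssim|A|^{\frac1{2d}}|B|^{\frac2q-\frac1{2d}} .
\end{align*}
This summation is used for the operator norm in \cite{Gu}. The same bound holds with $|A|$ and $|B|$ exchanged. Since $1/(2d)<1/q$, taking geometric means gives (A1).

The total variation of $m_k$ is $O(4^k)$, and so is the $L^1$ norm of its derivative in $z$ or $\mu$. Together with \eqref{mk} and the bound $\sum_k\min(2^{-k/2},4^k\sigma)\lesssim\sigma^{1/5}$, this shows that the kernel of $(\chi m)(D)$ is $O(\langle x\rangle^{-1/5})$ and is H\"older continuous in the parameter, uniformly in $x$. We obtain (A2) and the H\"older continuity of the blocks, which implies (A3).

For general $\lambda$, a dilation shows that (A1) gains the factor $\lambda^{2d/q-2}=\lambda^{-2/q}$. The decay and H\"older bounds for the blocks lose at most $\lambda^d$. A geometric mean with (A1) removes this loss, at the price of smaller exponents.
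\end{proof}

We split $\chi=\sum_\nu\chi_\nu$ into finitely many smooth real functions such that $\xi\cdot e_\nu\geq\frac34|\xi|$ on $\supp\chi_\nu$, for suitable unit vectors $e_\nu$. The proof above applies equally to $\chi_\nu(D)R_0(z)$.

\begin{lemma}\label{lem:major}
There is an admissible family of operators $\Gamma_{z,\rho}$, indexed by $z\in I_\pm$ and $\rho\geq1$, such that $\rho^{-1}R_0(z)^*\one_{B_\rho}R_0(z)\leq\Gamma_{z,\rho}$.
\end{lemma}

\begin{proof}
By complex conjugation we may assume that $\im z>0$. Let $\xi\cdot e_\nu\geq2c_1>0$ on $\supp\chi_\nu$. Choose a real Schwartz function $\psi$ with $\psi\geq1$ on $[-1,1]$ and $\supp\widehat\psi\subset[-c_1,c_1]$. Put
\[
\psi_\nu(x)=\psi(x\cdot e_\nu/\rho),\qquad\Phi_\nu(x)=\int_{x\cdot e_\nu/\rho}^\infty\psi(s)^2\,\rd s,\qquad u=\chi_\nu(D)R_0(z)f .
\]
Integration by parts gives
\[
\im\langle\chi_\nu(D)f,\Phi_\nu u\rangle
=\rho^{-1}\langle\psi_\nu u,(e_\nu\cdot D)\psi_\nu u\rangle+\im z\,\langle u,\Phi_\nu u\rangle
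\geq c_1\rho^{-1}\|\one_{B_\rho}u\|^2 .
\]
Hence we can take
\[
\Gamma_{z,\rho}=C\langle D\rangle^{-2}+C\sum_\nu\im\big(\chi_\nu(D)\Phi_\nu\chi_\nu(D)R_0(z)\big).
\]
The function $\Phi_\nu$ is bounded, and $\chi_\nu(D)$ is a rapidly decaying superposition of translations. So (A1), (A2) and H\"older continuity in $z$ are inherited from $\chi_\nu(D)R_0(z)$. For each $x$, the value $\Phi_\nu(x)$ is a bounded monotone function of $\rho$. Since $\chi_\nu(D)R_0(z)$ has a bounded kernel, the curve $\rho\mapsto\one_A\Gamma_{z,\rho}\one_A$ has length $O(|A|^{3/2})$ for every finite union of cubes $A$. This gives (A3).
\end{proof}

\section{Resolvent estimates for random potentials}

\subsection{A general bound}
Let $0<[V]<\infty$. We relabel the cubes as $Q_1,Q_2,\dots$ and choose $w_1\geq w_2\geq\dots>0$ such that
\[
\|V\|_{L^d(Q_k)}\leq w_k,\qquad\kappa:=\|w\|_{\ell^q}\leq2[V].
\]
In particular, $w_k\leq\kappa k^{-1/q}$. We write $P_k=\one_{Q_k}$, $P_{\leq n}=\sum_{k\leq n}P_k$, $P_{>n}=1-P_{\leq n}$ and $d_{ij}=1+\dist(Q_i,Q_j)$. For $K$ in an admissible family, let
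\begin{equation}\label{TG}
V_n=V_\omega P_{\leq n},\qquad T_n=V_n(1+KV_n)^{-1},\qquad G_n=K-KT_nK .
\end{equation}
The inverse is taken on the first $n$ cubes. If $K=R_0(z)$, then $G_n=(H_0+V_n-z)^{-1}$.

To allow for local singularities, put $U=(1+|V|/w_k)^{1/2}$ on $Q_k$. We interpret \eqref{TG} and similar identities by substituting $UKU$ for $K$ and $U^{-2}V$ for $V$. This replaces $T_n$ by $U^{-1}T_nU^{-1}$ and $G_n$ by $UG_nU$. The new potential is bounded by $w_k$ on $Q_k$.

The operators $UKU$ still satisfy (A2), (A3), and (A1) for unions of cubes, with constants independent of $V$. To see this, we may assume that $c\leq1/(8q)$. Write $U=\int_0^\infty\one_{U>t}\,\rd t$. For a union of cubes $A$ we have $|A\cap\{U>t\}|\lesssim|A|\min(1,t^{-2d})$, and $2d(1/q-c)\geq7/6$. This gives (A1). It also shows that replacing $U$ by $\min(U,M)$ changes each block $P_iUKUP_j$ by $O(M^{-1/6})$. Optimizing in $M$ transfers (A2), (A3) and H\"older continuity.

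\begin{proposition}\label{prop:random}
Let $\cK$ be admissible. There are $C,\delta>0$, depending only on $d$ and the admissibility constants, such that the following holds with probability at least $1-C[V]^q$. For all $K\in\cK$ and all $n$, the inverse in \eqref{TG} exists. Moreover, for all $i,j$ and $n\geq N\geq1$,
\[
\|P_iUG_nUP_j\|\leq C,\qquad\|P_iU(G_n-G_N)UP_j\|\leq CN^{-\delta}.
\]
\end{proposition}

The proof occupies the next three subsections. We may assume that $\kappa$ is small, and we make the substitution above. Let $v_k$ be the resulting potential on $Q_k$. Replacing $K$ and $v_k$ by
\[
\begin{pmatrix}0&K\\K^*&0\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}0&v_k^*\\v_k&0\end{pmatrix},
\]
we may assume that both are self-adjoint. Thus the operators $v_k=P_kv_kP_k$ are independent and centred, and $\|v_k\|\leq w_k$.

\subsection{Adding one cube at a time}
Fix $p_0\geq4q$ with $cp_0>2d$, and let $p=2p_0/c$. Fix $\gamma>0$ with $2\gamma\leq\min(1/(pq),c/(8dq))$. We set
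\[
W=\sum_kw_kP_k,\qquad\Lambda=\sum_kk^\gamma P_k,
\]
and we use three norms on block matrices:
\[
\|M\|_{\rm I}=\|\Lambda M\Lambda^{-1}\|_{\gS^p},\quad
\|M\|_{\rm II}^p=\sum_i\|P_iM\Lambda\|_{\gS^p}^p,\quad
\|M\|_{\rm III}^p=\sum_{i,j}\|P_iMP_j\|_{\gS^p}^p .
\]
We claim that every $K\in\cK$ satisfies
\begin{equation}\label{initial}
\|P_iKP_j\|_{\gS^p}\lesssim d_{ij}^{-c/2},\qquad\|WKW\|_{\rm I}\lesssim\kappa^2,\qquad\|KW\|_{\rm II}\lesssim\kappa .
\end{equation}
The first bound follows by interpolating (A1) and (A2). For the others we use the horizontal dyadic decomposition of $W$. Let $A_l$ be the union of the $Q_k$ with $2^l\leq k<2^{l+1}$, and let $h_l=2^{l/q}w_{2^l}$. Then $\|h\|_{\ell^q}\lesssim\kappa$. By (A1),
\[
\|\one_{A_l}WKW\one_{A_m}\|_{\rm I}\lesssim h_lh_m2^{-(c-\gamma)|l-m|}.
\]
For fixed $l-m$ these blocks form an orthogonal sum, and $\sum_l(h_lh_m)^p\lesssim\kappa^{2p}$. Summing over $l-m$ gives the second bound. Finally, the sequence $i\mapsto\|P_iK\one_{A_l}\|_{\gS^p}$ has $\ell^\infty$ norm $O(2^{l(1/q-c)})$ and $\ell^{p_0}$ norm $O(2^l)$. Its $\ell^p$ norm is therefore $O(2^{l(1/q-c/2)})$. Summing over $l$ gives the third bound.

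Start from $G_0=K$. As long as the inverses exist, define
\[
\beta_k=G_{k-1}P_k,\qquad\alpha_k=P_{>k}W\beta_k,\qquad t_k=v_k(1+P_kG_{k-1}P_kv_k)^{-1}.
\]
The factorization $1+KV_k=(1+KV_{k-1})(1+G_{k-1}v_k)$ shows that $T_k$ then exists and that $G_k=G_{k-1}-\beta_kt_k\beta_k^*$. We follow the triple
\begin{gather*}
X_n=(S_n,F_n,G_n)=(WKW,KW,K)-\sum_{k\leq n}\Xi_k(t_k),\\
\Xi_k(t)=(\alpha_kt\alpha_k^*,\ \beta_kt\alpha_k^*,\ \beta_kt\beta_k^*).
\end{gather*}
The sums telescope to
\begin{equation}\label{telescope}
P_iS_nP_j=w_iw_jP_iG_{\min(n,i-1,j-1)}P_j,\qquad F_nP_j=w_jG_{\min(n,j-1)}P_j .
\end{equation}
We measure increments of $X_n$ in the norm
\[
\tn{(S,F,G)}=\kappa^{-2}\|S\|_{\rm I}+\kappa^{-1}\|F\|_{\rm II}+\|FW^{-1}\|_{\rm III}+\|G\|_{\rm III}.
\]
Let $n_*\leq\infty$ be the first $n$ for which $\sup_{K\in\cK}\tn{X_n-X_0}>1$. This is a stopping time. (The supremum is measurable by the approximation in Section~\ref{sec:log}.)

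If $k\leq n_*$, then all blocks of $G_{k-1}$ are $O(1)$. Since $\kappa$ is small, $t_k$ exists, and
\[
t_k=v_k+w_k^2r_k,\qquad r_k=P_kr_kP_k,\qquad\|r_k\|\lesssim1 .
\]
For a finite set $J$ of integers $k\leq n_*$, put $\mathbf a=\sum_{k\in J}w_k\alpha_k$ and $\mathbf b=\sum_{k\in J}w_k\beta_k$. Then, for $k\in J$,
\begin{gather}
\|\Lambda^{\pm1}\mathbf a\Lambda^{\mp1}\|_{\gS^p}\lesssim\kappa^2,\qquad\|\mathbf b\|_{\rm II}\lesssim\kappa,\qquad\|\Lambda\alpha_k\|_{\gS^p}\lesssim\kappa,\label{boot1}\\
\|P_i\beta_k\|\leq Cd_{ik}^{-c}+e_{ik},\qquad\text{where }\sum_i\sum_{k\in J}e_{ik}^p\leq1 .\label{boot2}
\end{gather}
To check this, let $n=\max J-1<n_*$ and use \eqref{initial} and \eqref{telescope}. The matrix $\mathbf a$ consists of columns of the strictly lower triangular part of the self-adjoint matrix $S_n$, and triangular truncation is bounded on $\gS^p$ \cite{GK}. The matrix $\mathbf b$ consists of columns of $F_n$. Further, $\alpha_k^*=P_kF_{k-1}P_{>k}$ and $\beta_k-KP_k=(F_n-F_0)W^{-1}P_k$.

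The terms containing $r_k$ can now be estimated deterministically. With $\mathbf r=\sum_{k\in J}r_k$,
\[
\sum_{k\in J}\Xi_k(w_k^2r_k)=(\mathbf a\mathbf r\mathbf a^*,\mathbf b\mathbf r\mathbf a^*,\mathbf b\mathbf r\mathbf b^*).
\]
The operator $\mathbf r$ is bounded and commutes with $\Lambda$. Also, the $(i,j)$ block of $\mathbf b\mathbf r\mathbf a^*W^{-1}$ is $P_i\mathbf b\mathbf rP_{\leq j-1}\mathbf b^*P_j$. Hence \eqref{boot1} gives
\begin{equation}\label{drift}
\tn{\textstyle\sum_{k\in J}\Xi_k(w_k^2r_k)}\lesssim\kappa^2,\qquad\|\mathbf b\mathbf r\mathbf b^*\|_{\rm III}\lesssim\kappa^2(\min J)^{-2\gamma}.
\end{equation}

\subsection{Bound for a single kernel}
The remaining terms $\one_{k\leq n_*}\Xi_k(v_k)$ are martingale differences. For $N=1,2,4,\dots$, put
\[
Z_N(K)=\max_{n<2N}\ \tn{\textstyle\sum_{N\leq k\leq\min(n,n_*)}\Xi_k(v_k)} .
\]

\begin{lemma}\label{lem:single}
For $2\leq r<\infty$ and $K\in\cK$, we have $\|Z_N(K)\|_{L^r(\mathbf P)}\lesssim_r\kappa N^{-\gamma}$.
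\end{lemma}

\begin{proof}
Every finite sequence of $\gS^p$-valued martingale differences $y_k$ satisfies
\begin{equation}\label{BG}
\mathbf E\max_n\Big\|\sum_{k\leq n}y_k\Big\|_{\gS^p}^r\lesssim_{p,r}
\mathbf E\Big\|\Big(\sum_ky_ky_k^*\Big)^{1/2}\Big\|_{\gS^p}^r+\mathbf E\Big\|\Big(\sum_ky_k^*y_k\Big)^{1/2}\Big\|_{\gS^p}^r .
\end{equation}
This combines the inequalities of Doob and Kahane, the UMD property of $\gS^p$ (see \cite{HNVW}), and the noncommutative Khintchine inequality \cite{LP}. Applied to block diagonal operators, it also covers $\ell^p$ sums of $\gS^p$ norms. We bound both square functions pathwise.

Let $J=\{k:N\leq k<2N,\ k\leq n_*\}$, and write $\Delta(\xi)=\sum_{k\in J}\xi_kP_k$ for a scalar sequence $\xi$. Suppose that $y_k=a_kv_kb_k^*$, with $a_k=a_kP_k$ and $b_k=b_kP_k$. Then $y_ky_k^*\leq w_k^2\|b_k\|^2a_ka_k^*$. So the norm of the first square function is at most
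\[
\Big\|\Big(\sum_{k\in J}w_ka_k\Big)\Delta(\xi)\Big\|_{\gS^p},\qquad\xi_k=\|b_k\| .
\]
For the second we exchange $a$ and $b$. We will use
\begin{align}
\sum_i\|M\Delta(\xi^i)\|_{\gS^p}^p&\leq\|M\|_{\gS^p}^p\sup_k\sum_i|\xi^i_k|^p,\label{D1}\\
\|M\Delta(\xi)\|_{\gS^p}&\leq\|M\|_{\gS^p}^{1-1/p}\sup_k\|MP_k\|_{\gS^p}^{1/p}\,\|\xi\|_{\ell^p}.\label{D2}
\end{align}
The first follows from the Lieb--Thirring trace inequality $\|M\Delta\|_{\gS^p}^p\leq\tr(|M|^p|\Delta|^p)$ \cite{LT}. The second follows by interpolating between $\xi\in\ell^1$ and $\xi\in\ell^\infty$. By \eqref{boot1},
\[
\|\Lambda^{\pm1}\mathbf a\|_{\gS^p}\lesssim\kappa^2N^{\pm\gamma},\qquad
\|\Lambda^{-1}\alpha_k\|\lesssim\kappa N^{-2\gamma},\qquad
\Big(\sum_i\|P_i\mathbf b\|_{\gS^p}^p\Big)^{1/p}\lesssim\kappa N^{-\gamma}.
\]

For the norm I, the differences are $\Lambda\alpha_kv_k\alpha_k^*\Lambda^{-1}$. The last display and \eqref{boot1} bound both square functions by $C\kappa^3N^{-\gamma}$.

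For the norm III, the differences are $P_i\beta_kv_k\beta_k^*P_j$, with an extra factor $\one_{j>k}$ in the case of $FW^{-1}$. By \eqref{boot2}, the numbers $\xi_k^i=\|P_i\beta_k\|$ satisfy $\sum_i(\xi_k^i)^p\lesssim1$. So \eqref{D1} bounds both square functions by $C\kappa N^{-\gamma}$.

For the norm II, the differences are $P_i\beta_kv_k\alpha_k^*\Lambda$. The first square function is $O(\kappa^2N^{-\gamma})$. The second is at most $(\sum_i\|M\Delta(\xi^i)\|_{\gS^p}^p)^{1/p}$, where $M=\Lambda\mathbf a$ satisfies
\[
\|M\|_{\gS^p}\lesssim\kappa^2N^\gamma,\qquad\|MP_k\|_{\gS^p}\lesssim\kappa^2N^{-1/q}.
\]
Let $L^d=N^{1/(4q)}$. By \eqref{boot2},
\[
\xi_k^i\leq e_{ik}+Cd_{ik}^{-c}\one_{d_{ik}>L}+C\one_{d_{ik}\leq L}.
\]
By \eqref{D2}, the first term contributes $O(\kappa^2N^{\gamma-1/(pq)})$. By \eqref{D1}, the second contributes $O(\kappa^2N^\gamma L^{-c/2})$. The third involves $O(NL^d)$ values of $i$, each with $O(L^d)$ values of $k$. By the triangle inequality it contributes
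\[
O\big((NL^d)^{1/p}L^d\kappa^2N^{-1/q}\big)=O(\kappa^2N^{-1/(2q)}).
\]
By the choice of $\gamma$, all three contributions are $O(\kappa^2N^{-\gamma})$.
\end{proof}

\subsection{Removal of the logarithm}\label{sec:log}
We now take the supremum over $K$. For resolvents, a direct discretization of the energy would need a mesh that depends on the diameter of the support. Instead we show that $2N$ cubes, wherever they lie, distinguish only polynomially many kernels.

For a column $\beta=\beta P_k$, put
\[
\|\beta\|_*=\Big(\sum_i\|P_i\beta\|_{\gS^p}^p\Big)^{1/p}+\kappa^{-1}\|\Lambda W\beta\|_{\gS^p}.
\]
Then $\|KP_j\|_*\lesssim1$ by \eqref{initial}. Moreover, $\Xi_k(v_k)$ is a sesquilinear expression in $\beta_k$, of norm $O(\kappa)$ from $\|\cdot\|_*$ to $\tn{\cdot}$.

Let $K,K'\in\cK$ and $n<\min(2N-1,n_*)$. We have
\begin{equation}\label{crude}
T_n=V_n-V_nG_nV_n,\qquad T_n-T_n'=T_n(K'-K)T_n' .
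\end{equation}
The first identity gives $\|T_n\|\lesssim N$. Since $\beta_{n+1}=(K-KT_nK)P_{n+1}$, we obtain
\begin{equation}\label{lip}
|Z_N(K)-Z_N(K')|\lesssim\kappa N^{C}\max_{j<2N}\|(K-K')P_j\|_* .
\end{equation}

For $L\geq1$, let $A$ be the union of the first $L$ cubes and of all cubes within distance $L$ of the first $2N$. Then $|A|\lesssim NL^d$. The first bound in \eqref{initial}, together with (A1) applied to the sets $A_l\setminus A$, gives
\[
\|(1-\one_A)KP_j\|_*\lesssim L^{-c/4}\qquad(j<2N,\ K\in\cK).
\]
Interpolation with (A1) gives
\[
\|\one_A(K-K')P_j\|_*\lesssim|A|\,\|\one_A(K-K')\one_A\|^{1/2}.
\]
We take $L$ to be a large power of $2N$ and apply (A3). This yields a deterministic subfamily $\cK_N$ with at most $(2N)^{C_1}$ elements, such that every $K\in\cK$ has a partner $K'\in\cK_N$ for which \eqref{lip} is $O(\kappa/N)$. Choose $r\geq\max(q,2C_1/\gamma)$. By Lemma~\ref{lem:single},
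\[
\Big\|\sup_{K\in\cK}Z_N(K)\Big\|_{L^r}\lesssim\kappa N^{-\gamma+C_1/r}+\kappa N^{-1}\lesssim\kappa N^{-\gamma/2}.
\]

\begin{proof}[Proof of Proposition~\ref{prop:random}]
The dyadic sum $Z=\sum_NN^{\gamma/4}\sup_KZ_N(K)$ satisfies $\|Z\|_{L^r}\lesssim\kappa$. Thus $Z\leq1/2$ with probability at least $1-C\kappa^q$. On this event, \eqref{drift} gives
\[
\tn{X_n-X_0}\leq\tfrac12+C\kappa^2\leq1
\]
for every finite $n\leq n_*$ and every $K$. Hence $n_*=\infty$. This proves the existence of the inverses and the first bound. The second bound, with $\delta=\gamma/4$, follows from the definition of $Z$ and the second part of \eqref{drift}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:res}}
We deduce norm bounds from invertibility by passing to block matrices, as in the Hermitization and linearization arguments of random matrix theory.

\begin{lemma}\label{lem:T}
Let $\cK$ be admissible, let $\cG$ be an admissible family of bounded nonnegative operators, and let $\eps>0$. With probability at least $1-C[V]^q$, the conclusions of Proposition~\ref{prop:random} hold and
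\begin{equation}\label{Tbound}
\|\Gamma^{1/2}T_n\Gamma'^{1/2}\|\leq\eps,\qquad\|\Gamma^{1/2}(T_n-T_N)KP_j\|\leq CN^{-\delta}
\end{equation}
for all $K\in\cK$, $\Gamma,\Gamma'\in\cG$, $j\geq1$ and $n\geq N\geq1$. The constants depend only on $d$, $\eps$ and the admissibility constants.
\end{lemma}

\begin{proof}
We apply Proposition~\ref{prop:random} to the admissible family of all matrices
\[
\begin{pmatrix}K^*&\zeta\Gamma\\\zeta\Gamma'&K\end{pmatrix}\quad(0\leq\zeta\leq1/\eps),\qquad
\begin{pmatrix}K^*P_{\leq\nu}&\Gamma\\0&K\end{pmatrix}\quad(\nu\geq1).
\]
For (A3), note that $P_{\leq\nu}$ has at most $|A|+1$ different restrictions to a union of cubes $A$.

Write the first matrix as $\mathbf K_0+\mathbf K_1$, where $\mathbf K_0$ is its diagonal. Since $V$ is real,
\[
1+(\mathbf K_0+\mathbf K_1)V_n=\begin{pmatrix}1&\zeta\Gamma T_n\\\zeta\Gamma'T_n^*&1\end{pmatrix}(1+\mathbf K_0V_n).
\]
Hence $1-\zeta^2\Gamma T_n\Gamma'T_n^*$ is invertible. So is $1-\zeta^2YY^*$, where $Y=\Gamma^{1/2}T_n\Gamma'^{1/2}$. As this holds for all $0\leq\zeta\leq1/\eps$, we get $\|Y\|\leq\eps$.

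Let $J_n=1-T_nK$. For the second matrix, the upper right entry of the corresponding operator $G_n$ is $J_{\min(n,\nu)}^*\Gamma J_n$. Let $\phi\in\Ran P_j$ be a unit vector and $x_n=\Gamma^{1/2}J_n\phi$. Since $U\geq1$, Proposition~\ref{prop:random} gives
\[
\big|\langle x_\nu,x_n\rangle-\|x_N\|^2\big|\lesssim N^{-\delta}\qquad(N\leq\nu\leq n).
\]
The choices $\nu=N$ and $\nu=n$ yield $\|x_n-x_N\|^2\lesssim N^{-\delta}$. We now halve $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Apply Lemma~\ref{lem:T} to $\cK=\{R_0(z):z\in I_\pm\}$ and the family of Lemma~\ref{lem:major}. Then
\[
\|\one_{B_\rho}R_0(z)T_nR_0(z)\one_{B_{\rho'}}\|\leq\sqrt{\rho\rho'}\,\|\Gamma_{z,\rho}^{1/2}T_n\Gamma_{\bar z,\rho'}^{1/2}\|\leq\eps\sqrt{\rho\rho'} .
\]
Since $\|V_\omega\|_{L^d(Q_k)}\to0$, the operators $H_0+V_n$ converge to $H_\omega$ in the norm resolvent sense. Letting $n\to\infty$ gives \eqref{eq:res}.
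\end{proof}

\section{Carleman estimates}

\subsection{Smoothing}
For $E\in I$ and $\eta\in\R^d\setminus\{0\}$, let
\[
L_\eta=\e^{\eta\cdot x}(H_0-E)\e^{-\eta\cdot x}=(D+\I\eta)^2-E .
\]
On a ball, the potential term can be cancelled by a small correction of the solution.

\begin{lemma}\label{lem:local}
Let $\eps>0$ and $\lambda=1+|\eta|$, and let $B$ be a ball of radius $b\geq1/\lambda$. The following holds with probability at least $1-C[V\one_B]^q$, where $C=C(d,I,\eps)$. For every $E\in I$ and every $u\in H^2$ supported in $B$, there is $f\in H^2_{\rm loc}$ with $L_\eta f=V_\omega u$ and
\[
b^{-1}\big(\lambda\|f\|_{L^2(2B)}+\|\nabla f\|_{L^2(2B)}\big)\leq\eps\|(L_\eta+V_\omega)u\| .
\]
\end{lemma}

\begin{proof}
Put $\mu=(E+|\eta|^2)/\lambda^2$, which lies in a fixed compact subset of $(0,\infty)$. The function $m=(|\xi|^2+2\I\lambda^{-1}\eta\cdot\xi-\mu)^{-1}$ is locally integrable, and $K=\lambda^{-2}m(D/\lambda)$ inverts $L_\eta$ on compactly supported functions.

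As in \cite[Section 3.2]{CK}, localization in space smooths the symbol. Let $\ell=\lambda b$. Let $m_\ell$ be the symbol obtained by multiplying $\check m$ by $\psi(x/\ell)$, where $\psi\in C_c^\infty$ equals $1$ on $B_5$. Then $\widetilde K=\lambda^{-2}m_\ell(D/\lambda)$ satisfies $\one_{2B}K\one_{2B}=\one_{2B}\widetilde K\one_{2B}$. We claim that
\begin{equation}\label{smooth}
|m_\ell(\xi)|\lesssim\big(\big||\xi|^2-\mu\big|+1/\ell\big)^{-1}.
\end{equation}

Indeed, $m_\ell$ is the convolution of $m$ with a Schwartz function at scale $1/\ell$. So it suffices to test $m$ against an $L^1$-normalized bump on a box of side $c/\ell$, with $c$ small. If $||\xi|^2-\mu|\geq\mu/(2\ell)$ on the box, we use the size of $m$. Otherwise some coordinate satisfies $|\xi_l|\gtrsim1$ on the box. As a polynomial in $\xi_l$, the function $1/m$ has two roots with opposite real parts. One of them is therefore at distance $\gtrsim1$ from $\xi_l$. For the other we use
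\[
\Big|\int\frac{a(s)}{s-\zeta}\,\rd s\Big|\lesssim\|\widehat a\|_{L^1}\qquad(\zeta\notin\R).
\]
This gives the bound $O(\ell)$ and proves \eqref{smooth}.

Let $g=\im(|\xi|^2-\mu-\I/\ell)^{-1}+\langle\xi\rangle^{-2}$ and $\Gamma=\lambda^{-2}g(D/\lambda)$. By \eqref{smooth},
\[
\langle D/\lambda\rangle^2|\widetilde K|^2\lesssim(b/\lambda)\Gamma .
\]
As $E$ varies, the operators $K$ and $\Gamma$ form admissible families with uniform constants, by Proposition~\ref{prop:free}. We apply Lemma~\ref{lem:T} to $V\one_B$, with $n$ so large that the first $n$ cubes cover $B$. This gives
\[
\|\langle D/\lambda\rangle\widetilde KT_n\widetilde K\|\lesssim\eps b/\lambda .
\]
Now put $f=KV_\omega u$ and $y=(L_\eta+V_\omega)u$. Then $(1+KV_\omega)u=Ky$, so $V_\omega u=T_nKy$. Hence $f=\widetilde KT_n\widetilde Ky$ on $2B$, and the lemma follows after adjusting $\eps$.
\end{proof}

\subsection{From local to global bounds}
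Let $r=|x|\geq1$ and let $\tau$ be large. Define
\[
h=\tau\sqrt{\frac r{r+\tau}},\qquad\varphi=\int_1^r\frac{h(s)}s\,\rd s,\qquad\lambda=1+\frac hr,\qquad b=\frac r{\sqrt h}.
\]
Then $\sqrt{\tau/2}\leq h\leq\tau$. In particular, $\e^\varphi\leq r^\tau$, $b\ll r$ and $\lambda b\geq1$. We use the norms
\[
\|u\|_X=\big\|r\e^\varphi b^{-1}(\lambda|u|+|\nabla u|)\big\|_{L^2},\qquad\|f\|_Y=\|r\e^\varphi f\|_{L^2}.
\]

\begin{proposition}\label{prop:carleman}
There are $\rho_0,\tau_0,C$, depending only on $d$ and $I$, with the following property. For each $\tau\geq\tau_0$, with probability at least $1-C[V]^q$,
\begin{equation}\label{carleman}
\|u\|_X\leq C\|(H_\omega-E)u\|_Y
\end{equation}
for all $E\in I$ and all $u\in H^2$ with compact support in $\{|x|\geq\rho_0\}$.
\end{proposition}

\begin{proof}
We first prove \eqref{carleman} for $V=0$ and functions supported in $\{|x|\geq\rho_0/2\}$. Put $t=\log r$ and $w=r^{(d-2)/2}\e^\varphi u$, and denote $t$-derivatives by dots. Then $\|(H_0-E)u\|_Y$ is the norm of $(A+B)w$ in $L^2(\rd t\,\rd\theta)$, where
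\[
A=-\partial_t^2-\Delta_\theta+\tfrac14(d-2)^2-h^2-Er^2,\qquad B=2h\partial_t+\dot h .
\]
Integration by parts gives
\[
2\re\langle Aw,Bw\rangle=\int4\dot h|\dot w|^2+\big(4h^2\dot h+4Ehr^2-\dddot h\big)|w|^2 .
\]
Here $\dot h=h\tau/(2r+2\tau)$ and $|\ddot h|+|\dddot h|\lesssim h$. If $r\leq\tau$, then $\dot h\geq h/4$. If $r\geq\tau$, then $h\leq r$. So for large $\rho_0$,
\[
\|Aw\|^2+\int h(r+h)^2|w|^2\lesssim\|(A+B)w\|^2 .
\]
Pairing $Aw$ with $hw$ shows that the left side also controls $\int h|\nabla_{t,\theta}w|^2$. In the original variables this is the estimate for $V=0$.

For general $V$, cover $\{|x|\geq\rho_0\}$ by balls $\mathcal B_i$ with centres $x_i$ in this set and radii $b_i=b(x_i)$, such that the balls $2\mathcal B_i$ have bounded overlap. Choose a subordinate partition of unity $\psi_i$, and cutoffs $\widetilde\psi_i\in C_c^\infty(2\mathcal B_i)$ equal to $1$ on $\mathcal B_i$, all smooth at scale $b_i$. Let $\eta_i=\nabla\varphi(x_i)$, so that $1+|\eta_i|=\lambda(x_i)$. On $2\mathcal B_i$ the functions $r,\lambda,b$ are comparable to their values at $x_i$. Since $|\nabla^2\varphi|\lesssim b^{-2}$, we also have
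\[
\varphi(x)=\varphi(x_i)+\eta_i\cdot(x-x_i)+O(1)\qquad(x\in2\mathcal B_i).
\]

Bounded overlap and $q\geq d$ give $\sum_i[V\one_{\mathcal B_i}]^q\lesssim[V]^q$. So with probability at least $1-C[V]^q$, Lemma~\ref{lem:local} holds for every pair $(\mathcal B_i,\eta_i)$. We apply it to $\e^{\eta_i\cdot x}\psi_iu$ and undo the conjugation. This gives functions $f_i$ with $(H_0-E)f_i=V_\omega\psi_iu$ and
\[
\|f_i\|_{X(2\mathcal B_i)}\lesssim\eps\|(H_\omega-E)\psi_iu\|_Y .
\]
The function $\widetilde u=u+\sum_i\widetilde\psi_if_i$ satisfies
\[
(H_0-E)\widetilde u=(H_\omega-E)u+\sum_i[H_0,\widetilde\psi_i]f_i .
\]
Since $b^{-2}\leq\lambda/b$, the commutators of $H_0$ with $\psi_i$ and $\widetilde\psi_i$ are uniformly bounded from $X(2\mathcal B_i)$ to $Y$. Summing squares, we find
\[
\|\widetilde u-u\|_X+\|(H_0-E)\widetilde u-(H_\omega-E)u\|_Y\lesssim\eps\big(\|(H_\omega-E)u\|_Y+\|u\|_X\big).
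\]
We apply the free estimate to $\widetilde u$ and choose $\eps$ small enough to absorb $\|u\|_X$.
\end{proof}

\section{Spectrum and scattering}

It suffices to treat one compact interval $I\subset(0,\infty)$. We write $H=H_\omega$, and for integers $R$ we put
\[
H^R=H_0+V_\omega\one_{|x|>R},\qquad G(z)=(H-z)^{-1},\qquad G^R(z)=(H^R-z)^{-1}.
\]
Since $[V\one_{|x|>R}]\to0$, the following statements hold almost surely.
\begin{enumerate}[(i)]
\item For every $\eps>0$ there is $R$ such that $H^R$ satisfies \eqref{eq:res}.
\item There is $R$ such that $H^R$ satisfies \eqref{carleman} for infinitely many integers $\tau$.
\end{enumerate}
For (ii), note that the probability of the upper limit of a sequence of events is at least the infimum of their probabilities.

The potential $V_\omega$ is $H_0$-compact. Consequently, the $H^2$ norm of a function $u$ on a set is bounded by the $L^2$ norms of $u$ and $(H-z)u$ on a unit neighbourhood of that set, uniformly for bounded $z$. We call this the interior estimate.

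\subsection{Proof of Theorem \ref{thm:main}(a)}
We follow the scheme of Agmon \cite{Ag}. Fix $R$ as in (i) with $\eps=1$, and put $V_c=H-H^R$. Then
\begin{equation}\label{resid}
G(z)=G^R(z)-G^R(z)V_cG(z).
\end{equation}
Let $\rho_1=R+2$. It suffices to show that $\one_{B_{\rho_1}}G(z)\one_{B_{\rho_1}}$ is uniformly bounded on $I_+$. Indeed, \eqref{resid}, \eqref{AH} and the interior estimate then give $\|\one_{B_\rho}G(z)\one_{B_{\rho_1}}\|\lesssim\sqrt\rho$. Transposing and using \eqref{resid} again gives (a) on $I_+$, and taking adjoints gives it on $I_-$.

Suppose that the bound fails. Then there are $z_n\in I_+$ with $z_n\to E\in I$, and functions $\phi_n\to0$ in $L^2(B_{\rho_1})$, such that $u_n=G(z_n)\phi_n$ satisfies $\|u_n\|_{L^2(B_{\rho_1})}=1$. By \eqref{resid} and the interior estimate, the sequence $u_n$ is bounded in $H^2_{\rm loc}$. A subsequence converges in $H^1_{\rm loc}$ to a solution $u\neq0$ of $Hu=Eu$. Moreover,
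\begin{equation}\label{flux}
\im z_n\,\|u_n\|^2=\im\langle\phi_n,u_n\rangle\to0 .
\end{equation}

We first show that
\[
M(L)=L^{-1}\int_{L/2\leq|x|\leq4L}|u|^2\,\rd x
\]
decays faster than any power of $L$. Given $0<\eps<1$, choose $R'$ as in (i) and let $L\geq\max(R',\rho_1)$. Let $\psi_L$ be a cutoff, smooth at scale $L$, that vanishes on $B_L$ and equals $1$ outside $B_{2L}$. Then
\[
\psi_Lu_n=G^{R'}(z_n)g_n,\qquad g_n=[H_0,\psi_L]u_n .
\]
The functions $g_n$ converge in $L^2$ to a function $g$ supported in $\overline{B_{2L}}$, and $L\|g\|^2\lesssim M(L)$. By \eqref{flux},
\[
\im\langle g_n,G^{R'}(z_n)g_n\rangle=\im z_n\,\|\psi_Lu_n\|^2\to0 .
\]
Passing to the limit in \eqref{eq:res}, we obtain
\begin{equation}\label{far}
\|\cF_Eg\|^2\lesssim\eps M(L),\qquad L^{-1}\|\psi_Lu-R_0(E+\I0)g\|_{L^2(B_{64L})}^2\lesssim\eps^2M(L).
\end{equation}

Let $8L\leq|x|\leq64L$. By nonstationary phase, the kernel of
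\[
\chi_\nu(D)R_0(E\pm\I0)=\pm\I\int_0^\infty\chi_\nu(D)\e^{\mp\I t(H_0-E)}\,\rd t
\]
decays rapidly in the region $\pm y\cdot e_\nu\leq|y|/2$. Thus $\chi_\nu(D)R_0(E\pm\I0)g(x)$ is $O(L^{-\infty})\|g\|$ whenever $\pm x\cdot e_\nu\leq0$. One of the two signs always qualifies, and the two resolvents differ by $2\pi\I\cF_E^*\cF_E$. The contribution of $1-\chi$ is also $O(L^{-\infty})\|g\|$. Therefore
\[
|R_0(E+\I0)g(x)|\leq2\pi\sum_\nu|\chi_\nu(D)\cF_E^*\cF_Eg(x)|+O(L^{-\infty})\|g\| .
\]
Now \eqref{AH} and \eqref{far} give $M(16L)\lesssim(\eps+L^{-1})M(L)$, with a constant independent of $\eps$ and $L$. Since $\eps$ is arbitrary, $M$ decays faster than any power. By the interior estimate, the same is true with $\nabla u$ in place of $u$.

Next we use (ii). Let $L$ exceed $\rho_0$ and the radius in (ii). Since $\e^\varphi\leq r^\tau$, a cutoff at infinity shows that \eqref{carleman} applies to $\psi_Lu$. As $r\lambda/b\geq1$, we get
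\[
\e^{\varphi(3L)}\|u\|_{L^2(|x|\geq3L)}\lesssim L\,\e^{\varphi(2L)}\|[H_0,\psi_L]u\|
\]
for infinitely many $\tau$. But $\varphi(3L)-\varphi(2L)\to\infty$ as $\tau\to\infty$. So $u$ vanishes outside $B_{3L}$. A solution that vanishes on an open set vanishes identically if the potential is in $L^s_{\rm loc}$ with $s>d/2$ \cite{ABG,JK}. Hence $u=0$, a contradiction.

This proves the resolvent bound. By Stone's formula, the spectrum of $H$ in $(0,\infty)$ is purely absolutely continuous. The negative spectrum is discrete, so there is no singular continuous spectrum. \qed

\subsection{Proof of Theorem \ref{thm:main}(b)}
By complex conjugation it suffices to treat $t\to+\infty$. Let $\eps>0$ be small, depending only on $d$ and $I$. Almost surely there is $R$ such that Lemma~\ref{lem:T} holds for $V\one_{|x|>R}$, with
\[
\cK=\{R_0(z):z\in I_\pm\},\qquad\cG=\{\Gamma_{z,\rho}\}\cup\{\im R_0(z):z\in I_+\}.
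\]
In particular, $H^R$ satisfies \eqref{eq:res} and is purely absolutely continuous on $I$. We first compare $H^R$ with $H_0$.

For compactly supported $\phi\in L^2$, $\mu\in I$ and $z\in I_+$, put
\[
a_n(\mu,z)=\cF_\mu\big(1-T_n(z)R_0(z)\big)\phi .
\]
We use \eqref{Tbound} with $\Gamma=\im R_0(\mu+\I\sigma)$ and let $\sigma\to0$. This shows that $a_n$ converges to a limit $a$, with $\|a-a_n\|\lesssim_\phi n^{-\delta}$. With $\Gamma'=\Gamma_{\bar z,\rho}$ it also shows that
\begin{equation}\label{onshell}
\|a(\mu,z)-\cF_\mu\phi\|\leq\eps\sqrt\rho\,\|\phi\|\qquad\text{if }\phi\in L^2(B_\rho),\ \rho\geq1.
\end{equation}
By \eqref{crude} and the H\"older continuity in Proposition~\ref{prop:free},
\[
\|a_n(\mu,z)-a_n(\mu,z')\|\lesssim_\phi n^C|z-z'|^c .
\]
Choosing $n$ to be a small negative power of $|z-z'|$, we see that $a(\mu,\cdot)$ is H\"older continuous on $\overline{I_+}$, uniformly in $\mu$. For $z\in I_+$ and almost every $\mu\in I$,
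\begin{equation}\label{rep}
\cF_\mu G^R(z)\phi=\frac{a(\mu,z)}{\mu-z}.
\end{equation}

Let $\zeta$ be smooth and supported in the interior of $I$, and let $\check\zeta(s)=\frac1{2\pi}\int\e^{\I sE}\zeta(E)\,\rd E$. Define
\[
\Psi(t)=\int_0^\infty\check\zeta(s-t)\e^{-\I sH^R}\phi\,\rd s
=\lim_{\sigma\downarrow0}\frac1{2\pi\I}\int\e^{-\I tE}\zeta(E)G^R(E+\I\sigma)\phi\,\rd E .
\]
The first formula shows that $\Psi(t)-\e^{-\I tH^R}\zeta(H^R)\phi\to0$ as $t\to\infty$. The second formula and \eqref{rep} give
\[
\cF_\mu\e^{\I tH_0}\Psi(t)=\frac1{2\pi\I}\int\frac{\e^{\I t(\mu-E)}\zeta(E)a(\mu,E)}{\mu-E-\I0}\,\rd E .
\]
Write $a(\mu,E)=a(\mu,\mu)+(a(\mu,E)-a(\mu,\mu))$. The contribution of the first term converges boundedly to $\zeta(\mu)a(\mu,\mu)$. By H\"older continuity and the Riemann--Lebesgue lemma, that of the second converges boundedly to $0$.

Energies $\mu\notin I$ do not contribute. Indeed, choose a smooth $\zeta_1$ supported in $I$ with $\zeta_1\zeta=\zeta$. Then $\zeta_1(H^R)-\zeta_1(H_0)$ is compact, and $\e^{-\I tH^R}\zeta(H^R)\phi$ tends weakly to $0$.

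The vectors $\zeta(H^R)\phi$ span a dense subspace of $\Ran\one_I(H^R)$. We conclude that
\[
\widetilde\Omega=\operatorname*{s-lim}_{t\to\infty}\e^{\I tH_0}\e^{-\I tH^R}\one_I(H^R)
\]
exists. It maps $\Ran\one_I(H^R)$ isometrically into $\Ran\one_I(H_0)$, and
\[
\cF_\mu\widetilde\Omega\zeta(H^R)\phi=\zeta(\mu)a(\mu,\mu).
\]

We claim that this map is onto. Let $f\in\Ran\one_I(H_0)$ be orthogonal to its range. Since $\zeta$ is arbitrary, $\cF_\mu f$ is orthogonal to $a(\mu,\mu)$ for almost every $\mu\in I$. By separability and \eqref{onshell}, the exceptional set can be chosen independently of $\phi$. Then \eqref{onshell} gives
\[
\|\one_{B_\rho}\cF_\mu^*(\cF_\mu f)\|\leq\eps\sqrt\rho\,\|\cF_\mu f\|\qquad\text{for all }\rho\geq1 .
\]
For small $\eps$, the lower bound in \eqref{AH} forces $\cF_\mu f=0$. Hence $f=0$. It follows that $\e^{\I tH^R}\e^{-\I tH_0}\one_I(H_0)$ converges strongly to $\widetilde\Omega^*$, whose range is $\Ran\one_I(H^R)$.

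Finally, $H-H^R=\one_{B_{R+1}}V_c$, where $V_c=V_\omega\one_{|x|\leq R}$. By part (a), \eqref{eq:res} and the interior estimate,
\[
\sup_{z\in I_\pm}|\im z|\,\big(\|\one_{B_{R+1}}G(z)\|^2+\|V_cG^R(z)\|^2\big)<\infty .
\]
So the two factors are Kato smooth on $I$, for $H$ and $H^R$ respectively. The wave operators of the pair $(H,H^R)$ therefore exist and are complete on $I$ \cite[Theorems XIII.30 and XIII.31]{RS}. By the chain rule, $\Omega_+\one_I(H_0)$ exists and has range $\Ran\one_I(H)$. Exhausting $(0,\infty)$ by a sequence of intervals finishes the proof. \qed

\end{document}
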